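\documentclass[12pt]{extarticle}
\usepackage[letterpaper, total={7in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\P{\mathcal{P}}
\def\C{\mathcal{C}}
\def\ZZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\mis{\operatorname{mis}}
\def\MIS{\operatorname{MIS}}
\def\im{\operatorname{im}}

\title{Long-range order for maximal independent sets\\ in high-dimensional tori and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Z_L^d$ be the discrete torus whose side $L$ is divisible by $4$. We show that once $d$ exceeds an absolute constant, a uniformly random maximal independent set of $\Z_L^d$ has long-range order for every such $L$: it follows one of $4d$ induced matchings. As $L\to\infty$, the number of maximal independent sets is
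\[
(1+o(1))\cdot 4d\cdot e^{h_dL^d},\qquad\text{where}\qquad h_d=\frac{\ln 2}{4}+\frac{8d^2-12d+6}{16^d}+O\left(\frac{d^{O(1)}}{64^d}\right).
\]
The maximal independent sets of $\Z^d$ carry at least $d$ ergodic measures of maximal entropy, and these break the rotational symmetry of the lattice. The case $L=4$ sharpens the theorem of Kahn and Park on the hypercube in even dimensions. The proof combines a new container lemma, based on sampling and smoothing, with a contour expansion.
\end{abstract}

\section{Introduction}

A vertex set of a graph $G$ is a \emph{maximal independent set} if it spans no edge and every other vertex has a neighbor in it. We write $\MIS(G)$ for the family of these sets and $\mis(G)$ for their number.

Counting problems on the hypercube $\mathcal Q_n$ have often been the first step towards a phase transition on $\Z^d$. Korshunov and Sapozhenko~\cite{KS} showed that a typical independent set of $\mathcal Q_n$ lies almost entirely in one parity class. Galvin and Kahn~\cite{GK} carried Sapozhenko's container method~\cite{Sap} over to the lattice and proved phase coexistence for the hard-core model at an activity tending to $0$ with $d$; see~\cite{HP} for recent progress. For colorings and other nearest-neighbor models, Jenssen and Keevash~\cite{JK} treated tori of fixed side, and Peled and Spinka~\cite{PS} treated $\Z^d$. The difficulty on the lattice is that the volume grows while the degree stays fixed.

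For maximal independent sets, only the first step has been taken. Answering a question of Duffus, Frankl and R\"odl~\cite{DFR}, Ilinca and Kahn~\cite{IK} proved $\log_2\mis(G)\le(1/4+o(1))|V(G)|$ for triangle-free regular graphs of growing degree. Precise asymptotics were then found for the hypercube and for the graph $B(2d-1,d)$ formed by its two middle layers.

\begin{thm}[Kahn--Park~\cite{KP}]\label{thm:KP}
$\mis(\mathcal Q_n)=(1+o(1))\cdot 2n\cdot 2^{2^{n-2}}$.
\end{thm}

\begin{thm}[Balogh--Chen--Garcia~\cite{BCG}]\label{thm:BCG}
\[
\mis(B(2d-1,d))=(1+o(1))(2d-1)\exp\left(\frac{(d-1)^2}{2^{2d-1}}\binom{2d-2}{d-1}\right)2^{\binom{2d-2}{d-1}}.
\]
\end{thm}

In both graphs a typical maximal independent set picks one end of nearly every edge of a canonical induced matching. The authors of~\cite{BCG} propose finer estimates for the hypercube, and bounds for other families of graphs, as further directions.

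On lattices much less is known. Oh~\cite{Oh} studied the growth constant of the planar grid. Wang, Barg and Kashyap~\cite{WBK} weighted the sets $I\in\MIS(\Z^2)$ by $\lambda^{|I|}$ and proved phase coexistence for extreme values of $\lambda$; see also~\cite{BKW,BHW}. They point to the uniqueness of the measure of maximal entropy, which is the case $\lambda=1$, as a basic problem. To our knowledge, long-range order for the uniform measure was not known in any dimension. We prove it in all sufficiently high dimensions.

Let $L$ be a positive multiple of $4$ and $N=L^d$. A \emph{phase} is a pair $P=(j,s)\in[d]\times\Z_4$. In $\Z_L^d$ or $\Z^d$, set
\[
\phi_j(x)=x_j+2\sum_{i\ne j}x_i \pmod 4,\qquad Z_P=\{x:\phi_j(x)\in\{s,s+1\}\}.
\]
The set $Z_P$ induces a matching $M_P$ whose edges are parallel to $e_j$. We call it a \emph{canonical matching}; on the torus it has $N/4$ edges. Every choice of one end from each edge of $M_P$ extends to a unique maximal independent set. Let $\nu_P$ be the uniform measure on these $2^{N/4}$ sets.

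Our first result describes the typical structure. The set $Y$ below may consist of two balls arbitrarily far apart, and the error does not depend on $L$.

\begin{thm}\label{thm:structure}
There are absolute constants $d_0$ and $C$ such that the following holds for all $d\ge d_0$ and all $L\in4\mathbb N$. Let $I$ be uniform in $\MIS(\Z_L^d)$. For every $Y\subseteq\Z_L^d$, the law of $I\cap Y$ is within total variation distance $d^C16^{-d}|Y|$ of its law under $\frac1{4d}\sum_P\nu_P$. Moreover, with probability at least $1-d^C2^{-d}$ there is a phase $P$ such that $|I\setminus Z_P|\le2^{-d}N$ and $I$ meets all but at most $2^{-d}N$ edges of $M_P$.
\end{thm}

Let $h_d=\lim_{k\to\infty}k^{-d}\ln|\{I\cap[k]^d:I\in\MIS(\Z^d)\}|$ be the topological entropy of $\MIS(\Z^d)$, and put
\[
\beta_{d,L}=\begin{cases}(8d^2-12d+4)\,16^{-d}&\text{if }L=4,\\ (8d^2-12d+6)\,16^{-d}&\text{if }L\ge8.\end{cases}
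\]

\begin{thm}\label{thm:count}
There are absolute constants $d_0$ and $C$ such that the following holds for all $d\ge d_0$.
\begin{itemize}
\item[\rm(i)] For every $L\in4\mathbb N$,
\[
\mis(\Z_L^d)=4d\cdot2^{N/4}\exp\left(\left(\beta_{d,L}+O(d^C64^{-d})\right)N\right).
\]
\item[\rm(ii)] If $d$ is fixed and $L\to\infty$ through multiples of $4$, then $\mis(\Z_L^d)=(1+o(1))\cdot4d\cdot e^{h_dN}$. Consequently $h_d=\frac{\ln2}4+\beta_{d,8}+O(d^C64^{-d})$.
\end{itemize}
\end{thm}

Since $\Z_4^d$ is isomorphic to $\mathcal Q_{2d}$, part (i) refines Theorem~\ref{thm:KP} for even $n$ to
\[
\mis(\mathcal Q_n)=2n\cdot2^{2^{n-2}}\left(1+\frac{2(n-1)(n-2)}{2^n}+O\left(\frac{n^C}{4^n}\right)\right).
\]
As $d\to\infty$, it is an asymptotic formula for every $L\le60$. An exponential correction like the one in Theorem~\ref{thm:BCG} first appears at $L=16$, where it equals $e^{8d^2-12d+6}$.

A probability measure on $\MIS(\Z^d)$ is a \emph{Gibbs measure} if, given the configuration outside any finite set, all valid completions are equally likely. A periodic measure has \emph{maximal entropy} if its entropy per site is $h_d$.

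\begin{thm}\label{thm:lattice}
For every sufficiently large $d$ there are $4d$ mutually singular Gibbs measures $\mu_P$ on $\MIS(\Z^d)$, one for each phase. Each $\mu_P$ is invariant and ergodic under $(4\Z)^d$ and has maximal entropy, and $\mu_P$-almost surely $I\setminus Z_P$ has density at most $2^{-d}$. The shift action of $\Z^d$ on $\MIS(\Z^d)$ has at least $d$ ergodic measures of maximal entropy, and the $d$ that we construct are not invariant under permutations of the coordinates.
\end{thm}

The theory of~\cite{PS} does not apply here. Maximality is not a nearest-neighbor constraint, and our phases are related by rotations of the lattice rather than by permutations of colors. Following Kahn and Park~\cite{KP}, we measure a maximal independent set by how far its best induced matching falls short of $N/4$. The main new ingredient is a container lemma whose cost is negligible compared with this deficit, however small the deficit is relative to the volume. We then compare the phases by Pirogov--Sinai theory~\cite{PSi}, in the form given by Zahradn\'ik~\cite{Zah} and, on the torus, by Borgs and Imbrie~\cite{BI}. Containers and cluster expansions were combined on the hypercube by Jenssen and Perkins~\cite{JP}.

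Section~\ref{sec:tools} collects tools. Section~\ref{sec:rigid} shows that an induced matching with small local deficit is locally canonical. Section~\ref{sec:container} contains the container lemma. In Section~\ref{sec:contours} we define contours and bound their weights, and in Section~\ref{sec:proofs} we prove the three theorems.

\section{Tools}\label{sec:tools}

Throughout, $d$ is sufficiently large, $\T=\Z_L^d$ has vertex set $V$, and $D=2d$ is its degree. Implicit constants may depend on parameters declared to be fixed, but never on $d$ or $L$. The \emph{cost} of an object is the binary logarithm of the number of choices for it.

For $A\subseteq V$, let $B_r(A)$ be the set of vertices within distance $r$ of $A$, let $\partial A$ be the set of edges leaving $A$, and let $e(A)$ be the number of edges inside $A$. For fixed $r$ we have $|B_r(x)|=O(d^r)\le d^{r+1}$. A set is \emph{$r$-linked} if it is connected when vertices at distance at most $r$ are joined. A \emph{plaquette} is a set $\{x,x+e_i,x+e_j,x+e_i+e_j\}$ with $i\ne j$. Each vertex lies in $q=2d(d-1)$ plaquettes. Two distinct vertices have at most two common neighbors.

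\subsection{Isoperimetry and counting tools}

\begin{lemma}[Bollob\'as--Leader~\cite{BL}]\label{lem:iso}
If $A\subseteq V$ and $|A|\le N/2$, then $|\partial A|\ge|A|^{1-1/d}$.
\end{lemma}

Indeed, they prove $|\partial A|\ge\min_{r\in[d]}r|A|^{1-1/r}L^{d/r-1}$ already in the grid $[L]^d$, and each term is at least $|A|^{1-1/d}$.

\begin{lemma}\label{lem:walks}
Fix $r$. There are at most $d^{O(n)}$ $r$-linked sets of size $n$ containing a given vertex, and $O(d^{r/2})$ walks of length $r$ between two given vertices.
\end{lemma}

\begin{proof}
The first bound is the standard count of connected sets in a graph of degree $d^{O(1)}$. For the second, a coordinate in which the two vertices agree is either unused by the walk or used at least twice, so at most $r/2$ such coordinates are used.
\end{proof}

Consider a finite set of \emph{polymers} with real weights $K(\gamma)$ and a symmetric, reflexive relation $\not\sim$ of incompatibility. For a family $\mathcal F$ of polymers, let $\Xi(\mathcal F)$ be the sum of $\prod K(\gamma)$ over all sets of pairwise compatible polymers in $\mathcal F$. A \emph{cluster} $\C$ is a nonempty finite multiset of polymers whose incompatibility graph is connected. Its weight $\Phi(\C)$ is $\prod_{\gamma\in\C}K(\gamma)$ times a coefficient that depends only on this graph and the multiplicities. The coefficient is $1$ for a single polymer.

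\begin{thm}[Koteck\'y--Preiss~\cite{KoP}; see {\cite[Chapter 5]{FV}}]\label{thm:cluster}
Let $a,b\ge0$ be functions with $\sum_{\gamma'\not\sim\gamma}|K(\gamma')|e^{a(\gamma')+b(\gamma')}\le a(\gamma)$ for every $\gamma$. Then $\Xi(\mathcal F)=\exp\sum_{\C\subseteq\mathcal F}\Phi(\C)$ for every $\mathcal F$, and for every $\gamma$,
\[
\sum_{\C\ni\gamma}|\Phi(\C)|\exp\Big(\sum_{\gamma'\in\C}b(\gamma')\Big)\le|K(\gamma)|e^{a(\gamma)+b(\gamma)}.
\]
\end{thm}

\subsection{A stability lemma}

A vertex set is \emph{thin} if it induces a graph of maximum degree at most $1$. For $J\in\MIS(H)$, let $\im_H(J)$ be the largest number of edges in a thin set containing $J$. The next lemma is an explicit bipartite form of the stability version, due to Kahn and Park~\cite{KPs}, of the Hujter--Tuza theorem~\cite{HT}.

\begin{lemma}\label{lem:stab}
If $H$ is bipartite with $n$ vertices, then $\sum_{J\in\MIS(H)}(49/50)^{\im_H(J)}\le(7/5)^n$.
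\end{lemma}

\begin{proof}
We use induction on $n$. Deleting an isolated vertex does not change the sum, and deleting an isolated edge divides it by $2\cdot49/50=(7/5)^2$. So assume there are neither, and put $x=5/7$.

If $v\notin J$, then $J\in\MIS(H-v)$. If $v\in J$ and $U$ is a set disjoint from $J$ that contains the neighbors of $v$, then $J-v\in\MIS(H-v-U)$. Neither operation increases $\im$. If some $v$ has degree at least $3$, we split according to whether $v\in J$ and use $x+x^4<1$. Otherwise, if there is a leaf, then $J$ contains the leaf or its neighbor, which has degree $2$, and we use $x^2+x^3<1$. Otherwise take consecutive vertices $v_1,v_2,v_3,v_4$ of a cycle. Then $J$ contains $v_1$, or contains $v_2$, or contains $v_3$ but not $v_1$, and we use $2x^3+x^4<1$.
\end{proof}

\subsection{Canonical matchings}

Translations and coordinate permutations act transitively on the phases. For $P=(j,s)$ put $\bar P=(j,s+2)$, so that $Z_{\bar P}=V\setminus Z_P$. For $v\notin Z_P$, let $v^*$ be its partner in $M_{\bar P}$, and let $E(v)$ be the set of the $D-1$ edges of $M_P$ that contain a neighbor of $v$. We use four facts.

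\begin{itemize}
\item[(C1)] For each unit vector $\xi\perp e_j$, the edge $\{v+\xi,v^*+\xi\}$ belongs to $E(v)$. If $I$ meets one of these $D-2$ edges, then $v$ or $v^*$ has a neighbor in $I\cap Z_P$. Hence, if $I\in\MIS(\T)$ meets all edges of $E(v)$, then $v\in I$ if and only if $v$ has no neighbor in $I\cap Z_P$.
\item[(C2)] If $v'\notin Z_P\cup\{v,v^*\}$, then $|E(v)\cap E(v')|\le2$. Indeed, contracting $M_P\cup M_{\bar P}$ gives $\Z_{L/2}\times\Z_L^{d-1}$, where two vertices have at most two common neighbors.
\item[(C3)] Every ball of radius $3$ contains at least $D-1$ edges of $M_P$, and every ball of radius $7$ contains $\Omega(d^2)$ of them.
\item[(C4)] If $Q\ne P$, then every edge of $M_Q$ has at most one end in $Z_P$.
\end{itemize}

Let $\P_I(x)$ be the set of phases $P$ such that $I$ meets every edge of $M_P$ inside $B_7(x)$.

\begin{lemma}\label{lem:frozen}
Let $I\in\MIS(\T)$ and $I\cap B_8(x)\subseteq Z_P$. Then $P\in\P_I(x)$. If $\P_I(x)$ also contains a phase $Q\ne P$, then $I\cap B_5(x)=Z_P\cap Z_Q\cap B_5(x)$.
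\end{lemma}

\begin{proof}
The first assertion follows from maximality. For the second, (C4) shows that $I$ contains $Z_P\cap Z_Q\cap B_6(x)$, and that $Q\ne\bar P$. Applying (C4) to $Z_Q$ and $Z_{\bar Q}$, each edge of $M_P$ has exactly one end in $Z_Q$. For edges inside $B_6(x)$ this end is in $I$, so the other end is not.
\end{proof}

\begin{lemma}\label{lem:rare}
Let $Q\ne P$, let $y\in V$, let $A$ be a set of $O(1)$ vertices, and let $H$ be an induced subgraph of $\T[Z_P]$. At most $2^{N/4-\Omega(d^2)}$ sets $J\in\MIS(H)$ are such that $J\cup A$ meets every edge of $M_Q$ inside $B_7(y)$.
\end{lemma}

\begin{proof}
By (C3) and (C4), such a set $J$ contains $\Omega(d^2)$ prescribed vertices. On each remaining edge of $M_P$ there are at most two choices for $J$.
\end{proof}

\section{A locally large induced matching is locally canonical}\label{sec:rigid}

Fix a thin set $Z\subseteq V$. Its \emph{deficit} is $m(Z)=N/4-e(Z)$. Every plaquette $\square$ contains at most two vertices of $Z$. Define
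\[
m_x=\frac12\mathbf 1[x\text{ is an isolated vertex of }Z]+\frac1{8q}\sum_{\square\ni x}(2-|Z\cap\square|).
\]
Each $m_x$ is either $0$ or at least $1/(8q)$. Since $\sum_\square(2-|Z\cap\square|)=q(N/2-|Z|)$, we have $m(Z)=\sum_xm_x$. An edge is \emph{plain} if both or neither of its ends lie in $Z$. Let $k(x)$ be the number of plain edges at $x$, and call $x$ \emph{heavy} if $k(x)\ge d$.

\begin{lemma}\label{lem:deg}
If $k(x)\ge2$, then $(k(x)-1)^2\le24q\,m_x$. In particular $m_x\ge1/50$ for heavy $x$. Moreover, $\sum_x(k(x)-1)^2\le24D^2m(Z)$.
\end{lemma}

\begin{proof}
Let $k=k(x)\ge2$, so $x\notin Z$. Two orthogonal plain edges at $x$ span a plaquette with three vertices outside $Z$, and there are at least $k(k-2)/2$ such pairs. If $x\pm e_j\notin Z$, we also get such a plaquette at $x$, because for $i\ne j$ one of $x+e_i-e_j$, $x+e_i$, $x+e_i+e_j$ is outside $Z$. Thus $8q\,m_x\ge\max\{1,k(k-2)/2\}\ge(k-1)^2/3$.

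By regularity and $|Z|\le N/2$,
\[
\sum_x(k(x)-1)=4e(Z)-N+D(N-2|Z|)\ge-4m(Z).
\]
So at most $(4+24q)m(Z)$ vertices have $k(x)=0$, and the last assertion follows.
\end{proof}

Call $x$ \emph{clean} if $m_y=0$ for all $y\in B_2(x)$.

\begin{lemma}\label{lem:clean}
For each clean $x$ there is a unique phase $P(x)$ such that $Z$ and $Z_{P(x)}$ agree on $B_1(x)$. Adjacent clean vertices have the same phase.
\end{lemma}

\begin{proof}
If $m_y=0$, then $k(y)\le1$, and in each plaquette at $y$ an edge is plain exactly when the opposite edge is. Suppose that $x$ is clean and $k(x)=0$. Then $x\notin Z$, and $x+e_1$ is a non-isolated vertex of $Z$. The plain edge at $x+e_1$ is not orthogonal to $e_1$, since it would have a plain translate at $x$. So it is $\{x+e_1,x+2e_1\}$. Likewise $\{x+e_2,x+2e_2\}$ is plain. Translating both edges gives $k(x+e_1+e_2)\ge2$, a contradiction.

Hence $k(x)=1$. The plain edge at $x$, together with whether $x\in Z$, determines $P(x)$. Now let $x,y$ be adjacent and clean. If the plain edge at one of them is orthogonal to $xy$, then the plain edge at the other is its translate. Otherwise both plain edges equal $xy$, or both continue the line $xy$ outwards. In each case $P(x)=P(y)$.
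\end{proof}

\begin{prop}\label{prop:rigid}
Fix $\kappa>0$ and $\rho\in\mathbb N$. If $\sum_{y\in B_{\rho+26}(x)}m_y\le\kappa d$, then there is a phase $P$ with $|(Z\setminus Z_P)\cap B_\rho(x)|\le50\kappa$.
\end{prop}

\begin{proof}
The ball $B_{\rho+24}(x)$ contains $O(d^5)$ vertices that are not clean. Let $\zeta,\zeta'$ be independent sums of $12$ independent uniformly random unit vectors. By Lemma~\ref{lem:walks}, they take any given value with probability $O(d^{-6})$. For $z\in B_\rho(x)$, walk from $z+\zeta$ to $x+\zeta'$ as follows: add the steps of $\zeta'$, move $z$ to $x$ along a fixed shortest path, and remove the steps of $\zeta$. The walk has bounded length and stays in $B_{\rho+24}(x)$. Each of its vertices is $\zeta$ or $\zeta'$ plus an independent vector. So with probability $1-O(1/d)$ all of them are clean, and then $P(z+\zeta)=P(x+\zeta')$.

Taking $z=x$, we find one phase $P$ with $P(x+\zeta')=P$ with probability $1-O(1/d)$. Therefore
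\begin{equation}\label{eq:escape}
\mathbb P(z+\zeta\in Z\triangle Z_P)=O(1/d)\qquad\text{for every }z\in B_\rho(x).
\end{equation}

Let $H$ be the set of heavy vertices in $B_{\rho+26}(x)$, so $|H|\le50\kappa d$. Let $A$ be the set of vertices with at least $d$ neighbors in $H$. Any $a$ vertices of $A$ give $|H|\ge ad-a(a-1)$, so $|A|\le50\kappa$ for large $d$.

Consider vertices of $B_{\rho+12}(x)$. A vertex of $(Z\setminus Z_P)\setminus A$ has at least $D-2$ neighbors in $Z_P\setminus Z$, and at least $D/3$ of them are not heavy. A vertex of $Z_P\setminus Z$ that is not heavy has at least $d$ neighbors in $Z\setminus Z_P$, and at least $D/3$ of them are outside $A$. So a $12$-step random walk from a vertex of $B_\rho(x)\cap(Z\setminus Z_P)\setminus A$ stays in $Z\triangle Z_P$ with probability at least $3^{-12}$. By~\eqref{eq:escape} there is no such vertex.
\end{proof}

\section{Few maximal independent sets have a small induced matching}\label{sec:container}

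In the next proposition $W$ is a rough location of the defects. It may exceed the deficit by any fixed power of $d$. The first step of the proof is a sampling argument in the spirit of Maurey's empirical method~\cite{Pis}. It takes the place of Sapozhenko's $\varphi$-approximation. The second step is the usual greedy container algorithm.

\begin{prop}\label{prop:container}
Fix $C\in\mathbb N$. Let $m\ge1$, let $X,W\subseteq V$ with $|W|\le md^C$, and let $Z^\circ\subseteq V\setminus W$. Let $\mathcal J$ be the family of all $J\in\MIS(\T-X)$ with the following property. Among the thin sets $Z$ with $J\subseteq Z\subseteq V\setminus X$, the minimum deficit is $m$, and it is attained by a set $Z^*$ with $Z^*\setminus W=Z^\circ$. Then $|\mathcal J|\le2^{N/4-m/40}$.
\end{prop}

\begin{proof}
Fix $J\in\mathcal J$ and its set $Z^*$. The words ``heavy'' and $k(x)$ refer to $Z^*$.

\textbf{Step 1: an approximation of $Z^*$.} Let $\sigma=1$ on $Z^*$ and $\sigma=-1$ elsewhere. Let $T$ be the adjacency matrix of $\T$ multiplied by $-1/(D-2)$. Then $|(T\sigma-\sigma)(x)|=2|k(x)-1|/(D-2)$, so $\|T\sigma-\sigma\|_2^2=O(m)$ by Lemma~\ref{lem:deg}. Put $t=2C+2$. Since $\|T\|=D/(D-2)$, we get $\|T^t\sigma-\sigma\|_2^2=O(m)$.

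Let $W'$ contain each vertex of $W$ independently with probability $p=d^{-C-1}$, and set
\[
\tilde\sigma=\sigma\mathbf 1_{V\setminus W}+p^{-1}\sigma\mathbf 1_{W'}.
\]
The coordinates of $\tilde\sigma-\sigma$ are independent and have mean $0$. By Lemma~\ref{lem:walks},
\[
\mathbb E\|T^t(\tilde\sigma-\sigma)\|_2^2\le p^{-1}\sum_{x\in W}T^{2t}(x,x)=O(md^{2C+1-t})=O(m/d).
\]
Also $\mathbb E|W'|\le m/d$. By Markov's inequality we can fix $W'$ with $|W'|\le3m/d$ and $\|T^t\tilde\sigma-\sigma\|_2^2=O(m)$. Let
\[
Z_1=Z^\circ\cup\{x\in W:T^t\tilde\sigma(x)>0\}.
\]
Then $Z_1\triangle Z^*\subseteq W$ and $|Z_1\triangle Z^*|=O(m)$. The set $Z_1$ is determined by $W'$ and the signs on $W'$, so its cost is $O(m\log d/d)$.

\textbf{Step 2: a container.} Put $b=\lceil\sqrt d\,\rceil$. To \emph{prune} a set, repeat the following as long as possible: pick $v\in J$ with at least $b$ neighbors in the current set, and delete these neighbors. Suppose that the initial set has $O(m)$ vertices outside $Z^*$, all in $W$. Since $v\in Z^*$, each step deletes at least $b-1$ of them and at most one vertex of $Z^*$. So $O(m/b)$ vertices are picked, all from $B_1(W)$, and pruning costs $O(m\log d/b)$.

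Prune $Z_1$ to obtain $Z_2$, and note that $|Z^*\setminus Z_2|=O(m)$. Let $Z_3$ consist of $Z^\circ$ and the vertices of $W$ with fewer than $b$ neighbors in $Z_2$. Then $J\subseteq Z_3$. A vertex of $Z_3\setminus Z^*$ lies in $W$, and it is heavy or has at least $D/3$ neighbors in $Z^*\setminus Z_2$. Hence $|Z_3\setminus Z^*|=O(m)$.

Prune $Z_3$ to obtain $Z_4\supseteq J$. Let $Z$ be the set of vertices of $Z_4\setminus X$ with fewer than $b$ neighbors in $Z_4$. Then $J\subseteq Z\subseteq V\setminus X$, the graph $\T[Z]$ has maximum degree less than $b$, and $|Z\setminus Z^*|=O(m)$. The total cost of $Z$ is $O(m\log d/\sqrt d)$.

\textbf{Step 3: counting inside the container.} A plaquette with at least three vertices of $Z$ contains a two-edge path of $\T[Z]$. This path meets $Z\setminus Z^*$, because $Z^*$ is thin. There are $O(mb^2)$ such paths, and each lies in at most one plaquette. Therefore
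\[
q(|Z|-N/2)=\sum_\square(|Z\cap\square|-2)=O(mb^2)\quad\text{from above},
\]
that is, $|Z|\le N/2+O(m/d)$. Now $J\in\MIS(\T[Z])$, and $\im_{\T[Z]}(J)\le N/4-m$ by the minimality of $m$. By Lemma~\ref{lem:stab}, the number of $J\in\mathcal J$ with container $Z$ is at most
\[
(50/49)^{N/4-m}(7/5)^{N/2+O(m/d)}=2^{N/4}(49/50)^m2^{O(m/d)}.
\]
Since $\log_2(50/49)>1/40$, summing over $Z$ completes the proof.
\end{proof}

\section{Contours}\label{sec:contours}

\subsection{Labelings}

We would like to label each vertex by its phase, in such a way that the choices on the matching stay independent inside a region of constant label. The obstacle is that $\P_I(x)$ may contain several phases. We overcome it with signed weights.

For $I\in\MIS(\T)$, call $x$ \emph{regular} if $|\P_I(x)|=1$ and \emph{irregular} otherwise. The \emph{blocks} of $I$ are the maximal $140$-linked sets of irregular vertices. For a set $A$, let $\pi_I(A)=|\bigcap_{x\in A}\P_I(x)|$. A \emph{labeling} $\ell$ assigns to each vertex a phase or the symbol $*$. It is \emph{admissible} for $I$ if
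\begin{itemize}
\item[(a)] $\ell(x)\in\P_I(x)$ whenever $\ell(x)\ne*$;
\item[(b)] every vertex labeled $*$ is irregular;
\item[(c)] any two irregular vertices at distance at most $140$ have the same label.
\end{itemize}
In this case let $w(\ell,I)=\prod_A(1-\pi_I(A))$, where $A$ runs over the maximal $140$-linked subsets of $\ell^{-1}(*)$. These are the blocks labeled $*$. Otherwise let $w(\ell,I)=0$. A block $A$ takes one of $\pi_I(A)$ phases with weight $1$, or $*$ with weight $1-\pi_I(A)$. Hence
\begin{equation}\label{eq:unity}
\sum_\ell w(\ell,I)=1\qquad\text{for every }I\in\MIS(\T).
\end{equation}
For a function $F$ on $\MIS(\T)$, put
\[
\omega(\ell;F)=2^{-N/4}\sum_Iw(\ell,I)F(I),\qquad\omega(\ell)=\omega(\ell;1),\qquad\bar\omega(\ell)=2^{-N/4}\sum_I|w(\ell,I)|.
\]
The constant labeling $P$ has $\omega(P;F)=\nu_P(F)$ and $\bar\omega(P)=1$. A vertex is \emph{singular} if it is labeled $*$ or has a neighbor with a different label. Let $S(\ell)$ be the set of singular vertices.

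\begin{lemma}\label{lem:swap}
Let $U\subseteq V$, let $\Sigma$ be the set of ends of the edges in $\partial U$, and suppose that $\ell=P$ on $B_{190}(\Sigma)$. Let $\ell'$ equal $\ell$ on $U$ and $P$ elsewhere, and let $\ell''$ equal $P$ on $U$ and $\ell$ elsewhere. If $F$ depends only on $I\setminus B_3(U)$, then
\[
\omega(\ell;F)=\omega(\ell')\,\omega(\ell'';F)\qquad\text{and}\qquad\bar\omega(\ell)=\bar\omega(\ell')\,\bar\omega(\ell'').
\]
\end{lemma}

\begin{proof}
Let $\mathcal I_0$ consist of the maximal independent sets that meet every edge of $M_P$ inside $B_{20}(\Sigma)$. The labelings $\ell,P,\ell',\ell''$ give weight $0$ to all other sets. For $I_1,I_2\in\mathcal I_0$, form $I_1\star I_2$ by copying $I_1$ on $U$ and $I_2$ off $U$, with two changes. On the edges of $M_P\cap\partial U$ we copy $I_1$ at both ends. A vertex of $B_2(\Sigma)\setminus Z_P$ is included exactly when it has no included neighbor in $Z_P$.

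By (C1), this last rule then holds throughout $B_{10}(\Sigma)\setminus Z_P$. So $I_1\star I_2$ is independent and dominating on $B_9(\Sigma)$. The closed neighborhood of every other vertex is copied from one of $I_1,I_2$. Thus $I_1\star I_2\in\mathcal I_0$, and $(I_1,I_2)\mapsto(I_1\star I_2,I_2\star I_1)$ is an involution of $\mathcal I_0^2$.

Condition (a) is automatic on $B_{12}(\Sigma)$, and elsewhere it concerns a ball copied from one of the two sets. Conditions (b) and (c) and the factors $1-\pi_I(A)$ concern only $B_{147}(S(\ell))$, which is far from $\Sigma$, and each involves one side of $\partial U$ only. Hence
\[
w(\ell,I_1)\,w(P,I_2)=w(\ell',I_1\star I_2)\,w(\ell'',I_2\star I_1).
\]
Also $F(I_1)=F(I_2\star I_1)$. Summing over $I_1$ and $I_2$ gives both identities.
\end{proof}

\subsection{Small and large components}

Put $\Gamma(\ell)=B_{200}(S(\ell))$. The \emph{components} of $\ell$ are the connected components of $\Gamma(\ell)$. A component $\Gamma$ is \emph{small} if $\T-\Gamma$ has a component with more than $N-L^{d-1}$ vertices, called the \emph{exterior}. Otherwise it is \emph{large}. For small $\Gamma$, the other components of $\T-\Gamma$ are its \emph{holes}, and $\hat\Gamma$ is the union of $\Gamma$ and its holes. Lemma~\ref{lem:iso} gives
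\begin{equation}\label{eq:sizes}
|\hat\Gamma|\le(D|\Gamma|)^2\ \text{ if $\Gamma$ is small},\qquad|\Gamma|\ge L^{d-2}/D\ \text{ if $\Gamma$ is large}.
\end{equation}
For the second bound, apply the lemma to the complement of a component of $\T-\Gamma$ with more than $N/2$ vertices if there is one, and to every component otherwise.

The complement of a hole is connected. So a component $\Gamma'$ lying in a hole $A$ of $\Gamma$ is small and has $B_1(\hat\Gamma')\subseteq A$. If each of two small components lies in the exterior of the other, then $\hat\Gamma$ and $\hat\Gamma'$ are disjoint and non-adjacent.

A \emph{contour} is a labeling $\gamma$ that has exactly one component $\Gamma$, and this component is small. We write $|\gamma|=|\Gamma|$ and $\hat\gamma=\hat\Gamma$. The \emph{type} of $\gamma$ is its label on the exterior, and $\gamma(A)$ is its label on a hole $A$. The following lemma uses a cycle space argument like that of Tim\'ar~\cite{Tim}.

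\begin{lemma}\label{lem:extend}
For each small component $\Gamma$ of $\ell$ there is a unique contour with component $\Gamma$ that agrees with $\ell$ on $B_1(\Gamma)$.
\end{lemma}

\begin{proof}
View the labels as the basis of a free abelian group. On an oriented edge $xy$, let $\alpha(x,y)=\ell(y)-\ell(x)$ if $x,y\in\Gamma$, and $\alpha(x,y)=0$ otherwise. A plaquette containing an edge with $\alpha\ne0$ contains a singular vertex of $\Gamma$, so it lies inside $\Gamma$. Hence $\alpha$ sums to $0$ around every plaquette.

As $|\Gamma|<L^{d-1}$, in each direction some axis-parallel cycle avoids $\Gamma$. These $d$ cycles and the plaquettes generate all cycles of $\T$. So $\alpha$ is the gradient of a function $\gamma$, which we may take to equal $\ell$ on the connected set $\Gamma$. For each component $A$ of $\T-\Gamma$, the function $\gamma$ is constant on $B_1(A)$. Its value there is the label of a non-singular vertex of $\Gamma$, and thus a phase. So $\gamma$ is the required contour. Uniqueness is clear.
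\end{proof}

We identify a small component with its contour $\gamma$. To \emph{erase} $\gamma$ is to relabel all of $\hat\gamma$ by the type of $\gamma$. This removes $\gamma$ and the components in its holes, and leaves the others unchanged. Suppose that $\lambda$ arises from $\ell$ by erasing, and that the removed contours are $\gamma_1,\dots,\gamma_r$. Applying Lemma~\ref{lem:swap} with $U=\hat\gamma_i$, from the inside out, gives
\begin{equation}\label{eq:factor}
\omega(\ell;F)=\omega(\lambda;F)\prod_i\omega(\gamma_i),\qquad\bar\omega(\ell)=\bar\omega(\lambda)\prod_i\bar\omega(\gamma_i),
\end{equation}
provided that $F$ depends only on vertices outside $\bigcup_iB_3(\hat\gamma_i)$. Also, $\ell$ is determined by $\lambda$ and the $\gamma_i$.

\subsection{The weight of a labeling}\label{sec:net}

For each labeling $\ell$ with $S(\ell)\ne\emptyset$, fix a \emph{net} $R$, meaning a maximal subset of $S(\ell)$ whose pairwise distances exceed $70$. Put $n=|R|$. Then $S(\ell)\subseteq B_{70}(R)$ and $|\Gamma(\ell)|\le nd^{271}$. The part of $R$ in any one component of $\ell$ is $541$-linked.

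Let $W_0=B_{80}(R)$. Let $W_1$ be the union of $W_0$ and all components of $\T-W_0$ with fewer than $d^{166}$ vertices, and let $W=B_2(W_1)$. Since $|\partial W_0|\le nd^{83}$, we have $|W|\le nd^{253}$, and by Lemma~\ref{lem:iso} the graph $\T-W_1$ has at most $n+1$ components. For $x\notin W_1$, the labeling equals a single phase on $B_{10}(x)$. Hence, given $R$, there are at most $(4d)^{n+1}$ possibilities for the pair of sets
\[
X_0=\{x\notin W_1:x\notin Z_{\ell(x)}\},\qquad Z^\circ=\{x\notin W:x\in Z_{\ell(x)}\}.
\]

Now let $w(\ell,I)\ne0$, and put $J=I\setminus X_0$. Let $v\in I\cap X_0$ and $P=\ell(v)$. Since $I$ meets every edge of $M_P$ near $v$, (C1) shows that every neighbor of $v$ has a neighbor in $I\cap Z_P$, and this vertex belongs to $J$. So $J\in\MIS(\T-X_0)$, and $I$ is recovered from $J$ by adding the vertices that $J$ does not dominate.

Call $x\in R$ \emph{frozen} if $I\cap B_4(x)=Z_P\cap Z_Q\cap B_4(x)$ for some phases $P\ne Q$. Let $X$ be the union of $X_0$ and the sets $B_4(x)\setminus I$ for frozen $x$. Given $R$, the pair $(X,Z^\circ)$ has $d^{O(n)}$ possibilities. Fix a thin set $Z^*$ of minimum deficit subject to $J\subseteq Z^*\subseteq V\setminus X$. We call $m=m(Z^*)$ the \emph{deficit of the pair} $(\ell,I)$. For $x\in Z^\circ$, the edge of $M_{\ell(x)}$ through $x$ is an isolated edge of $\T-X$, so it lies in $Z^*$. Therefore $Z^*\setminus W=Z^\circ$.

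\begin{lemma}\label{lem:gain}
Every pair with $w(\ell,I)\ne0$ has deficit $m\ge nd/100$.
\end{lemma}

\begin{proof}
The balls $B_{35}(x)$ with $x\in R$ are disjoint, so it suffices to show that the local deficits $m_y$ of $Z^*$ sum to more than $d/100$ on each. Suppose that this fails at $x$. By Proposition~\ref{prop:rigid} with $\kappa=1/100$ and $\rho=9$, there is a phase $P$ with $I\cap B_9(x)\subseteq Z^*\cap B_9(x)\subseteq Z_P$. By Lemma~\ref{lem:frozen}, $P\in\P_I(y)$ for all $y\in B_1(x)$.

Since $x$ is singular, one of these $y$ is irregular, and Lemma~\ref{lem:frozen} shows that $x$ is frozen. Then $Z^*$ agrees with $I$ on $B_4(x)$. By (C3), $Z^*$ has at least $D-1$ isolated vertices in $B_3(x)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:net}
Let $R$ be a set of $n\ge1$ vertices.
\begin{itemize}
\item[\rm(i)] For each $I$, the sum of $|w(\ell,I)|$ over the labelings with net $R$ is at most $(8d)^n$.
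\item[\rm(ii)] For each $m_0\ge0$, the sum of $2^{-N/4}|w(\ell,I)|$ over the pairs with net $R$ and deficit at least $m_0$ is at most $d^{O(n)}2^{-\max\{m_0,\,nd/100\}/40}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each ball $B_{70}(x)$ with $x\in R$ meets at most one block $A$ of $I$. The labels of such a block have total absolute weight $\pi_I(A)+|1-\pi_I(A)|\le8d$. Any other block has no singular vertex, so its label is the phase of an adjacent regular vertex. This proves (i).

For (ii), fix $X$, $Z^\circ$ and the deficit $m$. By Lemma~\ref{lem:gain}, $|W|\le md^{253}$. So Proposition~\ref{prop:container} leaves at most $2^{N/4-m/40}$ choices for $J$, and hence for $I$. Now use (i) and sum over $X$, $Z^\circ$ and $m$.
\end{proof}

\subsection{The total weight of contours}

Put $\eps=d^{-271}$, so that $\eps|\Gamma(\ell)|\le n$. Define
\[
\delta=\sum_{\gamma:\,x\in\hat\gamma}\bar\omega(\gamma)e^{\eps|\gamma|},\qquad\eta=\sum_\lambda\bar\omega(\lambda)e^{\eps|\Gamma(\lambda)|}.
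\]
The first sum is over contours of all types and does not depend on $x$. The second is over labelings that have at least one component and no small component.

\begin{prop}\label{prop:peierls}
We have $\eta\le\exp(-L^{d-2}/d^{273})$ and $\delta\le d^{O(1)}16^{-d}$. Moreover, for each phase $P$, the pairs $(\gamma,I)$ with $\gamma$ a contour of type $P$ and $w(\gamma,I)\ne0$ can be split into \emph{basic} and \emph{non-basic} pairs so that the following hold.
\begin{itemize}
\item[\rm(i)] In a basic pair, $w(\gamma,I)=1$, $|\gamma|\le d^{210}$, and $\gamma$ uses only the labels $P$ and $*$.
\item[\rm(ii)] There are $(\beta_{d,L}+O(d^{O(1)}64^{-d}))N2^{N/4}$ basic pairs.
\item[\rm(iii)] The sum of $2^{-N/4}|w(\gamma,I)|\,|\hat\gamma|\,e^{\eps|\gamma|}$ over the non-basic pairs is at most $d^{O(1)}64^{-d}N$.
\end{itemize}
\end{prop}

\begin{proof}
By~\eqref{eq:sizes}, a labeling counted by $\eta$ whose net has size $n$ has at most $nd^{273}/L^{d-2}$ components. In particular $n\ge L^{d-2}/d^{273}$. Choosing one vertex of the net in each component costs at most $n$, so by Lemma~\ref{lem:walks} there are $d^{O(n)}$ such nets. Lemma~\ref{lem:net}(ii) now gives the bound on $\eta$. The bound on $\delta$ follows from (i)--(iii) and~\eqref{eq:sizes} by averaging over $x$. It remains to prove (i)--(iii).

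\textbf{Basic pairs.} A \emph{dipole} is a set $A=\{v,v'\}$ of two non-adjacent vertices outside $Z_P$ that are adjacent to the two ends of an edge of $M_P$. For any $A\subseteq V\setminus Z_P$ write $E(A)=\bigcup_{v\in A}E(v)$.

An edge of $M_P$ gives $D^2-3D+3$ dipoles if $L\ge8$, and $D^2-3D+2$ if $L=4$. By (C2), $c=|E(v)\cap E(v')|$ is $1$ or $2$. The dipole arises from exactly $c$ edges, and $|E(A)|=2D-2-c$. Since $2^c/c=2$ in both cases,
\begin{equation}\label{eq:dipoles}
\sum_{A\text{ dipole}}2^{-|E(A)|}=\beta_{d,L}N.
\end{equation}

Given a dipole $A$, take $A$, the ends of edges in $E(A)$ that are not adjacent to $A$, and one end of each other edge of $M_P$. By (C1) this independent set extends uniquely to a maximal one. We obtain $2^{N/4-|E(A)|}$ sets $I$. Call such a set \emph{basic} if $(I\setminus Z_P)\cap B_{200}(A)=A$ and $\P_I(y)\subseteq\{P\}$ for all $y\in B_{160}(A)$.

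By (C2), a given vertex outside $Z_P\cup A$ belongs to at most a $2^{5-D}$ fraction of these sets. Together with Lemma~\ref{lem:rare}, this shows that all but a $d^{O(1)}2^{-D}$ fraction are basic. Let $\gamma_I$ label $x$ by $P$ if $P\in\P_I(x)$ and by $*$ otherwise. For basic $I$, the labeling $\gamma_I$ is a contour with component inside $B_{209}(v)$, and $w(\gamma_I,I)=1$. These are the basic pairs. A basic set determines its dipole, which consists of its vertices adjacent to a missed edge of $M_P$. So (i) and (ii) follow from~\eqref{eq:dipoles}.

\textbf{Pairs of deficit at least $500d$.} A contour has a $541$-linked net, so there are $Nd^{O(n)}$ nets of size $n$. Also $|\hat\gamma|e^{\eps|\gamma|}\le d^{O(n)}$. By Lemma~\ref{lem:net}(ii), these pairs contribute at most
\[
N\sum_{n\ge1}d^{O(n)}2^{-(250d+nd/200)/40}\le64^{-d}N
\]
to the sum in (iii).

\textbf{Pairs of deficit less than $500d$.} Use the notation of Section~\ref{sec:net}. By Lemma~\ref{lem:gain}, $n=O(1)$, so $\Gamma(\gamma)$ lies in a ball $B_\rho(z)$ whose radius is an absolute constant. The complement of a ball is connected, as one can always move towards the antipode of $z$. So $\hat\gamma$ and $W_1$ also lie in $B_\rho(z)$, and $Z^*$ agrees with $Z_P$ outside $B_{\rho+2}(z)$.

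Apply Proposition~\ref{prop:rigid} with $\kappa=500$ and radius $\rho+20$. The phase it gives is $P$, by (C3) and (C4) applied around a vertex at distance $\rho+10$ from $z$. Hence $|J\setminus Z_P|=O(1)$. There are $Nd^{O(1)}$ choices for $z$, $R$, $X_0$ and $J\setminus Z_P$, and $|\hat\gamma|e^{\eps|\gamma|}\le d^{O(1)}$. We split into two cases.

\emph{Case 1: some singular vertex $y$ has a phase $Q\ne P$ in $\P_I(y)$.} The sets $I$ and $J$ agree on $B_7(y)$. Also $J\cap Z_P$ is a maximal independent set of the graph induced on $Z_P\setminus(X_0\cup B_1(J\setminus Z_P))$. By Lemmas~\ref{lem:rare} and~\ref{lem:net}(i), these pairs contribute at most $2^{-\Omega(d^2)}N$.

\emph{Case 2: there is no such vertex.} Then only the labels $P$ and $*$ occur, and $\P_I(x)=\emptyset$ at each vertex labeled $*$. So $\gamma=\gamma_I$ and $w(\gamma,I)=1$. Let $A$ be the set of vertices of $I$ that are adjacent to an edge of $M_P$ missed by $I$. Both ends of a missed edge have a neighbor in $A$. The vertices of $A$ are labeled $*$, so $A\subseteq J\setminus Z_P$ and $2\le|A|=O(1)$.

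The set $A$ determines $I$ on the edges of $E(A)$, and $I$ contains one end of each other edge of $M_P$. By (C2) only $O(1)$ edges are missed, so by (C1) the set $A\cup(I\cap Z_P)$ determines $I$. Thus $A$ accounts for at most $2^{N/4-|E(A)|}$ sets. If $|A|\ge3$, then $|E(A)|\ge3D-O(1)$ by (C2), and the total contribution is at most $d^{O(1)}8^{-D}N$. If $|A|=2$, then $A$ is a dipole and $I$ is one of the sets constructed above. The non-basic ones contribute at most $d^{O(1)}2^{-D}\beta_{d,L}N$. Since $8^{-D}=64^{-d}$, this proves (iii).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Comparing the phases}

A labeling has \emph{type} $P$ if all its components are small and erasing them leaves the constant labeling $P$. For $\Lambda\subseteq V$, let $\ZZ_P(\Lambda)$ be the sum of $\omega(\ell)$ over the labelings of type $P$ all of whose contours satisfy $B_1(\hat\gamma)\subseteq\Lambda$. For a contour $\gamma$ of type $P$, define
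\[
K(\gamma)=\omega(\gamma)\prod_{A\text{ hole of }\gamma}\frac{\ZZ_{\gamma(A)}(A)}{\ZZ_P(A)}.
\]
We shall see that the denominators are positive. Two contours of type $P$ are \emph{compatible} if their components are disjoint and non-adjacent. Let $\Xi_P(\Lambda)$ be the polymer partition function, with weights $K$, of the contours of type $P$ with $B_1(\hat\gamma)\subseteq\Lambda$.

Grouping labelings by their outermost contours and using~\eqref{eq:factor}, we get
\[
\ZZ_P(\Lambda)=\sum\prod_\gamma\Big(\omega(\gamma)\prod_A\ZZ_{\gamma(A)}(A)\Big)=\sum\prod_\gamma\Big(K(\gamma)\prod_A\ZZ_P(A)\Big).
\]
The sums are over families of contours of type $P$ whose sets $\hat\gamma$ are pairwise disjoint and non-adjacent and satisfy $B_1(\hat\gamma)\subseteq\Lambda$. The function $\Xi_P$ satisfies the second recursion too. By induction, $\ZZ_P(\Lambda)=\Xi_P(\Lambda)$ whenever the weights involved are defined.

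\begin{prop}\label{prop:PS}
Every $K(\gamma)$ is defined and satisfies $|K(\gamma)|\le\bar\omega(\gamma)e^{\eps|\gamma|/4}$. There is a real number $f=f(d,L)$ with $|f|\le\delta$ such that for every phase $P$ and every $\Lambda\subseteq V$, we have $\ZZ_P(\Lambda)>0$ and
\begin{equation}\label{eq:volume}
\big|\ln\ZZ_P(\Lambda)-f|\Lambda|\big|\le3\delta|\partial\Lambda|.
\end{equation}
Moreover, $f=\beta_{d,L}+O(d^{O(1)}64^{-d})$.
\end{prop}

\begin{proof}
Suppose that the first assertion holds for all contours with $|\hat\gamma|<v$, and temporarily give all other contours weight $0$. These truncated weights are invariant under translations and coordinate permutations. By the definition of $\delta$, Theorem~\ref{thm:cluster} applies with $a(\gamma)=\delta(D+1)|\gamma|\le\eps|\gamma|/4$ and $b(\gamma)=\eps|\gamma|/4$.

For a cluster $\C$, put $\|\C\|=\sum_{\gamma\in\C}|\gamma|$, and let $\hat\C=\bigcup_{\gamma\in\C}\hat\gamma$, which is a connected set. Summing over clusters of type $P=(j,s)$, we obtain for every vertex $x$
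\begin{equation}\label{eq:tail}
\sum_{\C:\,x\in\hat\C}|\Phi(\C)|e^{\eps\|\C\|/4}\le\delta.
\end{equation}
Let $f_P(x)=\sum_{\C:\,x\in\hat\C}\Phi(\C)/|\hat\C|$. A cluster contributes equally to $\ln\Xi_P(\Lambda)$ and to $\sum_{x\in\Lambda}f_P(x)$, unless $\hat\C$ contains a vertex of $\Lambda$ with a neighbor outside $\Lambda$. By~\eqref{eq:tail}, these two quantities differ by at most $\delta|\partial\Lambda|$.

By translation invariance, $f_P(x)$ depends only on $\phi_j(x)$. So $f=\frac14\sum_{i=0}^3f_P(x+ie_j)$ does not depend on $x$, and by symmetry it does not depend on $P$. Since $|f_P|\le\delta$ and $|\Lambda\triangle(\Lambda+ie_j)|\le i|\partial\Lambda|$, we have $|\sum_{x\in\Lambda}f_P(x)-f|\Lambda||\le2\delta|\partial\Lambda|$. This proves~\eqref{eq:volume} for the truncated $\Xi_P$.

Now let $|\hat\gamma|=v$. Each hole $A$ has $|A|<v$, so $\ZZ_Q(A)$ equals the truncated $\Xi_Q(A)$ for every $Q$. The terms $f|A|$ cancel in the ratios defining $K(\gamma)$, and $\sum_A|\partial A|\le D|\gamma|$. Hence $|K(\gamma)|\le\bar\omega(\gamma)e^{6\delta D|\gamma|}\le\bar\omega(\gamma)e^{\eps|\gamma|/4}$. This completes the induction, and~\eqref{eq:tail} and~\eqref{eq:volume} hold without truncation.

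Finally, $fN=\sum_\C\Phi(\C)$. A contour that uses only the labels $P$ and $*$ has $K(\gamma)=\omega(\gamma)$. So by Proposition~\ref{prop:peierls}, the clusters consisting of a single contour contribute $(\beta_{d,L}+O(d^{O(1)}64^{-d}))N$. By Theorem~\ref{thm:cluster} with $b=0$, the other clusters contribute at most
\[
\sum_\gamma|K(\gamma)|(e^{a(\gamma)}-1)\le d^{O(1)}\delta^2N
\]
in absolute value.
\end{proof}

\begin{prop}\label{prop:master}
Let $Y\subseteq V$ satisfy $d^{13}\delta|Y|\le1$, and let $F:\MIS(\T)\to[0,1]$ depend only on $I\cap Y$. Then
\[
2^{-N/4}e^{-fN}\sum_IF(I)=\sum_P\nu_P(F)+O\left(\eta+d^{14}\delta|Y|\right).
\]
\end{prop}

\begin{proof}
Put $Y^+=B_{10}(Y)$. Given a labeling $\ell$, erase every contour with $B_1(\hat\gamma)\cap Y^+=\emptyset$, and call the result $\lambda$. Let
\[
\Lambda_Q=\{x\notin\Gamma(\lambda)\cup Y^+:\lambda(x)=Q\}.
\]
The labelings that lead to $\lambda$ are obtained by inserting, for each $Q$, an arbitrary labeling counted by $\ZZ_Q(\Lambda_Q)$. By~\eqref{eq:unity} and~\eqref{eq:factor},
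\[
2^{-N/4}\sum_IF(I)=\sum_\lambda\omega(\lambda;F)\prod_Q\ZZ_Q(\Lambda_Q).
\]
By~\eqref{eq:volume}, the logarithm of the product differs from $fN$ by at most $4D\delta(|\Gamma(\lambda)|+|Y^+|)$. So the $4d$ labelings without components give the main term, with an error within the stated bound.

Any other $\lambda$ is determined by its set of contours, each of which has $\hat\gamma\cap B_{11}(Y)\ne\emptyset$, and by the labeling left after erasing them. By~\eqref{eq:factor}, these labelings satisfy
\[
\sum_\lambda\bar\omega(\lambda)e^{\eps|\Gamma(\lambda)|}\le(4d+\eta)e^{\delta|B_{11}(Y)|}-4d=O(\eta+d^{14}\delta|Y|).
\]
Since $4D\delta\le\eps$, the result follows.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Proposition~\ref{prop:master} with $Y=\emptyset$ and $F=1$ gives
\begin{equation}\label{eq:count}
\mis(\T)=(4d+O(\eta))\,2^{N/4}e^{fN}.
\end{equation}
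Part (i) follows from Propositions~\ref{prop:peierls} and~\ref{prop:PS}.

For (ii), fix $d$, and let $L\le L'$ be large multiples of $4$. On either torus, a cluster with $\|\C\|\le L/2$ has $\hat\C$ inside a box of side $L/2$. By~\eqref{eq:sizes}, the clusters of this kind with $x\in\hat\C$ are the same on the two tori. Their weights also agree. Indeed, the proof of Lemma~\ref{lem:swap} with $U=\hat\gamma$ is unchanged when $I_1$ lives on one torus and $I_2$ on the other. It shows that $\omega(\gamma)$ is the same on both, and hence so is $K(\gamma)$.

By~\eqref{eq:tail}, $|f(d,L)-f(d,L')|\le2e^{-\eps L/8}$. So $f(d,L)$ tends to a limit $f_\infty$, and $N(f(d,L)-f_\infty)\to0$. By~\eqref{eq:count}, $\mis(\T)=(1+o(1))\,4d\,2^{N/4}e^{f_\infty N}$.

It remains to identify $h_d$. Each member of $\MIS(\T)$ lifts to a periodic member of $\MIS(\Z^d)$. Conversely, the restriction of a member of $\MIS(\Z^d)$ to $[L-1]^d$ extends to a member of $\MIS(\T)$, with changes inside the box only on its boundary. Hence $h_d=\lim N^{-1}\ln\mis(\T)=\frac{\ln2}4+f_\infty$.
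\end{proof}

\subsection{Typical structure}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The first assertion is trivial if $Y=\emptyset$ or if $d^C16^{-d}|Y|\ge1$. Otherwise it follows on dividing the formula of Proposition~\ref{prop:master} by~\eqref{eq:count}.

Call $x$ a \emph{$P$-site} if $I\cap B_8(x)\subseteq Z_P$ and $\P_I(x)=\{P\}$. A vertex is a $P$-site for at most one $P$. Under $\nu_P$, a vertex outside $Z_P$ lies in $I$ with probability $2^{1-D}$. With Lemma~\ref{lem:rare}, this shows that under $\nu_P$ each vertex is a $P$-site with probability at least $1-d^{O(1)}4^{-d}$. Applying the first assertion with $Y=B_8(\{x,y\})$, we get for all $x,y\in V$
\begin{equation}\label{eq:twopoint}
\mathbb P(x\text{ and }y\text{ are both $P$-sites for some }P)\ge1-d^{O(1)}4^{-d}.
\end{equation}
Let $\theta_P$ be the proportion of $P$-sites. Averaging over $x$ and $y$ gives
\[
\mathbb E\max_P\theta_P\ge\mathbb E\sum_P\theta_P^2\ge1-d^{O(1)}4^{-d}.
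\]
By Markov's inequality, with probability at least $1-d^{O(1)}2^{-d}$ some $\theta_P$ is at least $1-2^{-d}$. Neither a vertex of $I\setminus Z_P$ nor an end of a missed edge of $M_P$ is a $P$-site, so the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\mu$ be a weak subsequential limit, as $L\to\infty$, of the periodic lifts of the uniform measures on $\MIS(\Z_L^d)$. It is a translation-invariant Gibbs measure. By Shearer's inequality, the entropy of a box $\Lambda$ under the uniform measure on $\MIS(\T)$ is at least $|\Lambda|N^{-1}\ln\mis(\T)$. So $\mu$ has maximal entropy. Almost every ergodic component of $\mu$ under $(4\Z)^d$ is again a Gibbs measure of maximal entropy~\cite[Chapters 14 and 15]{Geo}.

The bound~\eqref{eq:twopoint} passes to $\mu$. By the ergodic theorem, the $P$-sites almost surely have a density $\theta_P$, which is constant on each ergodic component, and $\mathbb E_\mu\max_P\theta_P\ge1-d^{O(1)}4^{-d}$. Hence some ergodic component $\mu_P$ is a Gibbs measure of maximal entropy with $\theta_P\ge1-2^{-d}$ almost surely. Translations and coordinate permutations carry it to a measure $\mu_Q$ with the same properties for every phase $Q$. These measures are mutually singular, because $\sum_Q\theta_Q\le1$.

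Averaging $\mu_{(j,0)}$ over the translations modulo $(4\Z)^d$ gives a $\Z^d$-ergodic measure of maximal entropy. Under it, almost surely $\theta_{(j,s)}>1/2$ for some $s$. So these $d$ measures are distinct, and none of them is invariant under all coordinate permutations.
\end{proof}

\section{Concluding remarks}

We expect that the measures $\mu_P$ are the only ergodic periodic measures of maximal entropy, but we have not proved this. We made no attempt to optimize $d_0$, and it would be interesting to find the smallest dimension in which the measure of maximal entropy is not unique. When $4\nmid L$, the canonical matchings do not fit on the torus, and the correct analogue of Theorem~\ref{thm:count} is open.

One may also weight $I$ by $\lambda^{|I|}$, as in~\cite{WBK}. A canonical matching then has weight about $(2\lambda)^{N/4}$, a parity class has weight $\lambda^{N/2}$, and the sparsest maximal independent sets have weight $\lambda^{o(N)}$. This suggests that in high dimensions the order found here persists for $1/2<\lambda<2$, with first-order transitions near both ends of this interval.

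\end{document}
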